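\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Polynomial integrals of billiards in space]
{Convex billiards in three-dimensional space with one polynomial integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the billiard inside a smooth closed surface of positive
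curvature in $\R^3$. We prove that a single non-constant first
integral, polynomial of any degree in the velocity, forces the surface
to be an ellipsoid or a surface of revolution. If the surface is not an
ellipsoid, all such integrals are polynomials in the angular momentum
about the axis. This solves the three-dimensional analogue of Bolotin's
polynomial version of the Birkhoff conjecture, without assuming
complete integrability.
\end{abstract}

\maketitle

\section{\bf Introduction and main results}

\subsection{Birkhoff billiards in space}
Let $\Omega\subset\R^3$ be a convex domain bounded by a closed
$C^\infty$ surface $S$ of positive Gaussian curvature. A particle
travels along straight lines in $\Omega$ and is reflected elastically
from $S$. We determine all $S$ for which this motion has a conservation
law, other than the energy, that is polynomial in the velocity.

In the plane the question goes back to Bolotin \cite{Bo}. Glutsyuk
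\cite{Gl}, building on work of Bialy and Mironov \cite{BM1}, proved
that only ellipses occur. A proof of the smooth near-boundary Birkhoff
conjecture in the plane has recently been announced in \cite{OA}.

In space, rigidity is known for invariant objects of special geometric
form. Only ellipsoids have caustics \cite{Be}, \cite{Gr} or a
Joachimsthal integral \cite{AT}, and only spheres have the Gutkin
property \cite{Bi}. Bialy has asked which tables have invariant
hypersurfaces in the phase space \cite[Bialy's Problem 4]{Open}. Cones
give unexpected integrable examples \cite{MY}, and even the right
formulation of the Birkhoff conjecture in higher dimensions is regarded
as unsettled \cite{Bis}. We know of no earlier classification of convex
tables in space with one polynomial integral, even a quadratic one.

\subsection{Polynomial integrals}

\begin{definition}
A \emph{polynomial integral} is a function $F(x,v)$ of
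$x\in\overline\Omega$ and a unit vector $v$, polynomial in $v$ with
continuous coefficients, with the following properties.

1. $F(x+tv,v)=F(x,v)$ whenever $x,\,x+tv\in\overline\Omega$.

2. $F(x,v)=F(x,v-2\langle v,n\rangle n)$ for $x\in S$, where $n$ is the
inward unit normal at $x$.
\end{definition}

Put $M=x\times v$. There are two classical examples.

\begin{example}
The ellipsoid $\sum x_i^2/a_i=1$ has the integral
$\sum a_iv_i^2+|M|^2$.
\end{example}

\begin{example}\label{rev}
Every surface of revolution about the $x_3$-axis has the integral
$M_3$.
\end{example}

Example \ref{rev} shows how the problem differs from the planar one.
The integral need not be constant on the tangent lines, the boundary
need not be algebraic, and nothing is assumed about the dynamics on a
level set.

\subsection{Space of lines}
The even and odd parts in $v$ of an integral are integrals, and each
extends to a homogeneous polynomial in $v$. By condition 1 it is a
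Killing tensor, hence a homogeneous polynomial in $(v,M)$ \cite{Th}.
(Continuous coefficients are handled by mollification, as in
\cite{BM}.) We call an integral \emph{reduced} if it is real,
homogeneous of degree $N\ge1$ and not divisible by $|v|^2$.

Extend the scalar product bilinearly to $\C^3$ and put
$$\LL_E=\{(v,M)\in\C^6:\ v\ne0,\ \langle v,M\rangle=0,\ |v|^2=E\},
\qquad \LL=\LL_1.$$
Thus $\LL$ is the complexified space of oriented lines. Each $\LL_E$ is
symplectic, with the bracket
\begin{equation}\label{bracket}
\{f,g\}=\langle M,f_M\times g_M\rangle+
\langle v,f_M\times g_v+f_v\times g_M\rangle .
\end{equation}
We write $X_f$ for the Hamiltonian vector field of $f$, and $F^0$ for
the restriction of $F$ to $\LL_0$, that is, to the null lines.

\subsection{Main result and corollaries}

\begin{theorem}\label{main}
Let $S\subset\R^3$ be a closed convex $C^\infty$ surface of positive
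Gaussian curvature. The billiard inside $S$ has a non-constant
polynomial integral if and only if $S$ is an ellipsoid or a surface of
revolution. If $S$ is a surface of revolution other than an ellipsoid,
every polynomial integral is a polynomial in the angular momentum about
its axis.
\end{theorem}

In particular, two independent polynomial integrals, commuting or not,
exist only for ellipsoids. We note two more consequences.

\begin{corollary}
Suppose $S$ is neither an ellipsoid nor a surface of revolution.

1. Every integral of the billiard flow which is real analytic near
$\overline\Omega\times\{v=0\}$ is a function of $|v|^2$.

2. For any smooth potential $U$ on $\overline\Omega$, every integral of
the billiard with Hamiltonian $H=\frac12|v|^2+U(x)$ which is polynomial
in $v$, has smooth coefficients and is conserved at all energies is a
polynomial in $H$.
\end{corollary}

\begin{proof}
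In the first case each homogeneous part in $v$ is a polynomial
integral. In the second case the leading homogeneous part is a
polynomial integral of the free billiard, so it equals $c|v|^{2m}$.
Subtract $c(2H)^m$ and repeat.
\end{proof}

\begin{remark}
Cones \cite{MY} and helicoidal surfaces have polynomial integrals, so
some global hypothesis on $S$ is needed. We do not treat dimensions
above three, or a single invariant hypersurface.
\end{remark}

\subsection{Method}
The starting point is the method of Bialy and Mironov \cite{BM}, which
has its roots in \cite{BM1} and in Tabachnikov's paper \cite{Ta}. One
views the integral as a polynomial on the space of trajectories and
expands the reflection law at grazing incidence. The result is a total
derivative along the boundary, which is then examined at complex
points. Here this shows that, unless $S$ is a quadric, no non-zero
integral vanishes on all tangent lines.

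A given integral $F$ has no reason to vanish there, and our main step
is to use this conclusion in the opposite direction. It implies that
repeated complex reflections of the tangent lines produce infinitely
many hypersurfaces in $\LL$, all invariant under $X_F$. From this we
deduce that the orbits of $X_F$ are algebraic curves, parametrized by
rational, trigonometric or elliptic functions of time. Their periods on
the null lines then determine $F$. Besides the sources cited below, we
borrow Painlev\'e's small parameter test for single-valuedness, and the
use of null directions from the theory of polynomial integrals of
geodesic flows \cite{Ko}.

Section \ref{null} collects facts about null lines, and Section
\ref{alg} reduces the problem to algebraic $S$. The equation at grazing
incidence is derived in Section \ref{remarkable}. Sections \ref{ring}
and \ref{flow} describe the ring of integrals and the flow of its
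generator. Section \ref{mainproof} completes the proof.

\section{\bf Null lines}\label{null}

We recall the twistor description of null lines, see \cite{PR}.
Identify $\C^3$ with the traceless $2\times2$ matrices. The null
vectors are the nilpotent matrices $v=\xi\det(\xi,\cdot)$,
$\xi\in\C^2$. The null line through $x$ with direction $v$ is encoded
by $Z=(\xi,x\xi)\in\C^4$. We shall use the following standard facts.

\begin{enumerate}
\item The null lines through $x$ form a line $l_x\subset\C P^3$, which
is Legendrian for the contact structure $\langle v,dx\rangle=0$. This
structure comes from a symplectic form on $\C^4$, and the contact plane
at $z$ is $z^\perp$. All Legendrian lines form a smooth quadric
threefold $Q\supset\C^3$. One of them is $l_\infty=\{\xi=0\}$.

\item Conformal Killing tensors of degree $m$, even local ones, are
exactly the forms of degree $2m$ in $Z$. Quadratic forms are the
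functions $\langle q(x),v\rangle$ with $q$ a conformal Killing field;
we denote both by $q$. The field is an infinitesimal similarity if the
form vanishes on $l_\infty$, and a translation if it vanishes there to
second order.

\item The vector $v$ is quadratic in $\xi$, and $M$ is bilinear in
$\xi$ and $x\xi$. So for a reduced integral, $F^0$ is a non-zero form of
degree $2N$ with multiplicity at least $N$ along $l_\infty$.

\item Complex conjugation acts on $\C P^3$ with no fixed points and no
invariant planes. It preserves $l_\infty$, and is the antipodal map of
$l_x$ for real $x$.
\end{enumerate}

\begin{lemma}\label{power}
Let $F$ be a reduced integral.

(a) If $F^0$ is a polynomial in two linear forms, then it depends on
$\xi$ only.

(b) If $F^0=cq^N$ with $q$ quadratic, and $S$ is not a sphere, then $q$
is proportional to a rotation field tangent to $S$.
\end{lemma}

\begin{proof}
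(a) The form $F^0$ is a product of linear forms from one pencil. By (3)
one factor vanishes on $l_\infty$. By (4) its conjugate is an
independent factor which also vanishes on $l_\infty$. These two span
the pencil.

(b) We may take $q$ real. By (3) it is an infinitesimal similarity, so
it has at most two zeros on $S$. The reflection law says that at each
point of $S$ the vector $q$ is tangent or normal. Hence the open set
$\{\langle q,n\rangle\ne0\}\subset S$ has finite boundary, and is empty
or dense. A surface orthogonal to a conformal Killing field is umbilic,
so the set is empty. Thus the flow of $q$ consists of similarities
preserving the compact set $S$, and these are rotations.
\end{proof}

Our aim from now on is to prove that $F^0=cq^N$.

\section{\bf Algebraicity of the boundary}\label{alg}

Call $S$ \emph{algebraic} if it is real analytic and semialgebraic.

\begin{proposition}\label{algebraic}
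If $F$ is a reduced integral, then either $F^0=cq^N$ or $S$ is
algebraic.
\end{proposition}

\begin{proof}
Let $G$ be the squarefree part of $F^0$. By (4) its degree is even, say
$2r$, and we may take $G$ real. If $r=1$, then $F^0=cG^N$. Assume
$r\ge2$.

For generic $x$ the form $G$ has $2r$ distinct roots on $l_x$. Let
$\Gamma_x$ be the finite group of M\"obius maps preserving them. For
real $x$ the antipodal map normalizes $\Gamma_x$. So the fixed set of
$\Gamma_x$ in the hyperbolic ball is convex and centrally symmetric,
and $\Gamma_x\subset SO(3)$. The reflection in $n^\perp$ acts on $l_x$
as the half-turn about $n$.

Outside a proper algebraic set $V$, the axes of the half-turns in
$\Gamma_x$ form finitely many distinct local analytic line fields. Add
to $V$ the zeros of $\langle n,\operatorname{curl}n\rangle$ for those
fields $n$ for which this function is not identically zero. Then
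$S\setminus V$ is locally a leaf of a real analytic foliation whose
normal $n$ is such an axis at every point. We claim that this leaf lies
in an algebraic surface of degree at most $24$. This is clear for a
spherical leaf, so we work near a non-umbilic point.

Take coordinates $(u,y_1,y_2)$ such that the leaves are $u=const$ and
$y$ is constant on their orthogonal trajectories. The null covectors
are given by $p_u^2+\gamma_u(y,p)=0$, where $\gamma_u$ is a positive
quadratic form in $p=(p_1,p_2)$. The function $G^2$ is even in $p_u$,
so on null covectors it equals a binary form $P(u,y,p)$. Its
conservation along null lines reads
$2p_u\partial_uP+\{P,\gamma_u\}=0$. Both signs of $p_u$ occur, so
\begin{equation}\label{sep}
\partial_uP=0,\qquad \{P,\gamma_u\}=0 .
\end{equation}

\emph{Step 1. The line field $n$ is not rational, and $\Gamma_x$ is not
dihedral of order $2m$ with odd $m\ge3$.}

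Otherwise $\Gamma_x$ contains a rotation of order $m$ about a rational
line field $e$, where either $m=2$ and $e=n$, or $m\ge3$ is odd. Let
$\mathcal U$ be the bundle over $Q$ of linear forms on $l_x$, so that
$\det\mathcal U=\OO(1)$. Represent $e$ by a section of
$\Sym^2\mathcal U\otimes\OO(j)$ vanishing only in codimension two or
more, and discard its zeros. Restricting to the pencil of Legendrian
lines through a point shows that $j\ge0$. If $j=0$, then $e$ is a
quadratic form in $Z$.

We show that $(m-1)j\le1$. The incidence variety $\{(x,z):z\in l_x\}$
is a $\C P^1$-bundle over $\C P^3$. So each component of the zero set
of $G$ in it is the preimage of a surface in $\C P^3$. If one root of
$e$ is a root of $G$, then by reality both are, and therefore $j=0$.

Otherwise write $e=\alpha\beta$ pointwise. The expression
$$(\alpha^m\wedge\beta^m)/(\alpha\wedge\beta)$$
is a polynomial of degree $m-1$ in $e$, and it does not vanish even
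when $\alpha=\beta$. It defines a rank two subbundle
$\mathcal T\subset\Sym^m\mathcal U$, generically spanned by
$\alpha^m,\beta^m$, with $\det\mathcal T=\OO(1-(m-1)j)$. The roots of
$G$ form $s=2r/m\ge2$ free orbits of the rotation, so $G$ is a section
of the subbundle $\Sym^s\mathcal T\subset\Sym^{2r}\mathcal U$. Its
discriminant is a non-zero section of $(\det\mathcal T)^{s(s-1)}$,
which gives the inequality. Three cases remain.

If $m=2$ and $j=0$, the leaves are orthogonal to a conformal Killing
field. Then they are umbilic, contrary to our choice.

If $m=2$ and $j=1$, the discriminant is a non-zero constant. Since $Q$
minus a set of codimension two is simply connected, the $r$ factors of
$G$ in $\mathcal T$ are single-valued. So $G=q_1\cdots q_r$, where the
$q_i$ are pairwise independent conformal Killing fields tangent to the
leaves. Reflection in $S$ exchanges the two roots of $q_i$, so
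$F^0=c\prod q_i^{m_i}$. No $q_i$ is a translation, because the
curvature is positive. By (3), every $q_i$ is then a similarity. Thus
the real infinitesimal similarities tangent to our leaf form a Lie
algebra of dimension at least two, which embeds in $so(3)\oplus\R$. It
contains $so(3)$ or a homothety field. The leaf is then spherical or
conical, a contradiction.

If $m\ge3$, then $j=0$. Decompose $G$ into components proportional to
$\alpha^{r+i}\beta^{r-i}$, of weight $i$ under rotations about $e$. In
a frame adapted to $e$, differentiation along lines changes weights by
at most $2$. The terms which change them by $\pm2$ are multiples of the
shear of $e$, which is zero. The weights in $G$ differ by multiples of
$m\ge3$, so each component is itself a conformal Killing tensor. A
component with $i\ne0$ vanishes only on $\{e=0\}$, and with different
multiplicities at the two roots. Hence $e$ is a product of two linear
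forms in $Z$, and $G$ is a polynomial in them. By Lemma \ref{power}(a)
the roots of $G$ do not depend on $x$. So $n$ is constant, a
contradiction.

\emph{Step 2. The coordinates $y$ can be chosen so that $P$ and all
$\gamma_u$ are even in $p_1$ and in $p_2$.}

By Step 1 the group $\Gamma_x$ is not cyclic, so it is polyhedral or
dihedral of order divisible by $4$. Hence it contains a half-turn about
an axis orthogonal to $n$. This gives a $\gamma_u$-orthogonal
reflection of the $p$-plane which preserves $P$. If $P$ has at least
three distinct linear factors, only finitely many linear maps preserve
it. By (\ref{sep}) the reflection is then independent of $u$, and we
take coordinates along its eigendirections.

Otherwise $r=2$, and $G$ is a quadratic form in $v$ with distinct
eigenvalues $a_i$ and unit eigenvectors $e_i$, one of which is $n$. Put
$c_i=\langle\nabla_{e_i}e_j,e_k\rangle$ for cyclic $(i,j,k)$. The
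conformal Killing equation gives $\sum(a_j-a_k)c_i=0$, and $e_i^\perp$
is integrable exactly when $c_j+c_k=0$. As $n$ is not rational, its
analytic continuation gives a second integrable field $e_i^\perp$. It
follows that all $c_i$ vanish. We obtain a triply orthogonal system,
and use its coordinates.

\emph{Step 3. Proof of the claim.}

Write $\{\,,\}=\{\,,\}_1+\{\,,\}_2$ according to the pairs $(y_i,p_i)$.
By parity, (\ref{sep}) splits into $\{P,\gamma_u\}_i=0$, $i=1,2$. Since
$P$ depends on both $p_1$ and $p_2$, we get
$\{\gamma_u,\gamma_{u'}\}_i=0$ for all $u,u'$. So each $\gamma_{u_0}$
is a conformal Killing tensor. Its trace-free part has polynomial
entries of degree at most $4$ in $x$. The discriminant of its
characteristic polynomial vanishes on the leaf $u=u_0$. It is not
identically zero, since the leaf is not umbilic. This proves the claim.

\emph{Step 4. The whole surface.}

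For $x\in S$ consider the real polynomials whose restriction to $S$ is
flat at $x$. They form a prime ideal $I_x$ of height at most one. By the
claim, for a dense set of $x$ it contains a non-zero polynomial of
bounded degree. By compactness this holds for all $x$. So $I_x=(f_x)$
with $f_x$ irreducible. Let $d=\deg f_{x_0}$ be the largest of the
degrees.

Near $x_0$ the polynomials of degree at most $d$ in $I_x$ form a line.
This line is the kernel of a finite jet map of constant rank, so $f_x$
can be chosen smooth in $x$. Its derivatives with respect to the
parameter $x$ lie in $I_x$ again. Hence the line is locally constant.
The set $\{x: f_{x_0}\in I_x\}$ is therefore open and closed, and
$S\subset\{f_{x_0}=0\}$. Now $S$ is the closure of a union of
components of the regular part of this set, so it is semialgebraic. A
$C^\infty$ semialgebraic surface is analytic
\cite[Proposition 8.1.8]{BCR}.
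\end{proof}

\section{\bf Remarkable equation}\label{remarkable}

\emph{Until the last subsection of the paper, $S$ is algebraic, is not
an ellipsoid, and has a non-constant polynomial integral.}

The complex Zariski closure of $S$ is irreducible. Let $S^\circ$ be the
set of its smooth points with non-null normal, and put
$$\NN_E=\{(x,v):\ x\in S^\circ,\ v\ne0,\ |v|^2=E\}.$$
In local arguments near real points we also use the complexification of
the analytic surface $S$ in place of $S^\circ$. Write $v=p+wn$, and
regard the tangential part $p$ as a covector. We have the projection
$\pi:\NN_E\to\LL_E$ and the reflection $\sigma:w\mapsto-w$. We omit
$\pi$ when pulling back functions. The form
$\lambda=\langle p,dx\rangle$ is $\sigma$-invariant, and $d\lambda$ is
the pull-back of the symplectic form.

The unit tangent vectors form an irreducible hypersurface
$\Sigma=\{w=0\}\subset\NN_1$. The map $\pi$ is a local biholomorphism
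where $w\ne0$, and has a fold at generic points of $\Sigma$. Let $Y$ be
the geodesic vector field on $\Sigma$, and write $\dot f=Yf$. Let $k$
be the normal curvature, a function on $\Sigma$. It is positive on the
unit tangent bundle $\Sigma_\R$ of $S$.

Denote by $R\subset\C[\LL]$ and $K\subset\C(\LL)$ the sets of
polynomial and of rational functions which are $\sigma$-invariant on
$\NN_1$. Then $R$ is the Poisson algebra of complex polynomial
integrals. For a homogeneous integral $f$ the field $X_f$ lifts to the
field $(f_v-\mu v,-f_x)$ on every $\NN_E$, where
$\mu=\langle f_v,n\rangle/w$. The lift is regular, because $f$ is even
in $w$. It commutes with $\sigma$, and so it is tangent to $\Sigma$.

The next lemma is the analogue of the remarkable equation of \cite{BM}.
Such expansions also underlie the theory of glancing rays \cite{Me}.

\begin{lemma}
Let $b$ be a meromorphic function on $\LL$, and let
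$b=w^jb_0+O(w^{j+1})$ along $\Sigma$, with $b_0\not\equiv0$. Then $j$
is even and
\begin{equation}\label{rem}
b-b\circ\sigma=\frac{2b_0}{3k}\,\frac{\dot I}{I}\,w^{j+1}+O(w^{j+2}),
\qquad I=b_0^3k^j .
\end{equation}
\end{lemma}

\begin{proof}
The order $j$ is even because $\pi$ is a fold. Use the coordinates
$(x,e,w)$, where $e=p/|p|$. The normal section in the direction $e$ is
the graph of $\frac12kt^2+\frac16\dot kt^3+\dots$. So the line $(x,v)$
meets the surface again at a distance $L$, with normal velocity $-w'$,
where
$$w=\tfrac12kL+\tfrac16\dot kL^2+O(L^3),\qquad
w'=\tfrac12kL+\tfrac13\dot kL^2+O(L^3).$$
Hence $L=2w/k+O(w^2)$ and $w'=w+\frac{2\dot k}{3k^2}w^2+O(w^3)$. Up to
$O(w^2)$, the point $(x,e)$ moves by the geodesic flow for time $L$.
The function $b=w^jb_0+w^{j+1}b_1+\dots$ has the same value at both
ends of the chord. Comparing the coefficients of $w^{j+1}$ we get
$b_1=\frac1k\bigl(\dot b_0+\frac{j\dot k}{3k}b_0\bigr)$, which is
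(\ref{rem}).
\end{proof}

\begin{proposition}\label{key}
The restriction of $R$ to $\Sigma$ is injective, and its image consists
of first integrals of $Y$.
\end{proposition}

\begin{proof}
For $0\ne b\in R$ equation (\ref{rem}) gives
$$b_0^3k^j=const\quad\text{along geodesics},$$
including the complex ones. For $j=0$ this is the second statement.
Suppose $j>0$. As $b$ is a polynomial, $b_0$ has no poles on $\Sigma$.
So $\{k=0\}$ is a union of components of the zero set of a first
integral, and is invariant under $Y$. A geodesic with $k\equiv0$ is a
straight line. Near a non-umbilic point of $S$, the form $k$ vanishes
in two distinct non-null complex directions. Thus $S^\circ$ is doubly
ruled, and hence a quadric. This was excluded.
\end{proof}

Let $\rho:(v,M)\mapsto(-v,-M)$ be the reversal of orientation.

\begin{lemma}\label{divisor}
Let $D$ be a $\rho$-invariant effective divisor on $\LL$. Suppose that
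the part of $\pi^*D$ which dominates $S^\circ$ is $\sigma$-invariant.
Then $2D$ is the divisor of an element of $R$. Consequently $K$ is the
fraction field of $R$, and no non-zero element of $K$ vanishes on
$\Sigma$.
\end{lemma}

\begin{proof}
The divisor $D$ comes from the Grassmannian of lines, so it is the
divisor of a form $\Xi(v,M)$. For generic $x\in S^\circ$ the ratio
$\Xi\circ\sigma/\Xi$ has no zeros or poles on the complex sphere
$|v|^2=1$. It is therefore constant there, and equals $\pm1$. So
$\Xi^2\in R$. For $g\in K$ apply this to the sum of the polar divisors
of $g$ and $g\circ\rho$. We get $\Xi^2g\in R$.
\end{proof}

The field $K$ is algebraically closed in $\C(\LL)$. Indeed, the order
of vanishing along $\Sigma$ is trivial on $K$, hence on its algebraic
extensions. If $g$ is algebraic over $K$, then so is $g-g\circ\sigma$.
This function vanishes on $\Sigma$, so it is zero.

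\section{\bf The ring of integrals}\label{ring}

\begin{proposition}\label{generator}
We have $R=\C[F]$ for a reduced integral $F$. The generic level set of
$F$ in $\LL$ is irreducible.
\end{proposition}

\begin{proof}
By Proposition \ref{key} the transcendence degree of $R$ is at most
two. Suppose it is two. By Zariski's theorem \cite{Za}, the
intersection of a normal finitely generated algebra with a subfield of
transcendence degree at most two of its fraction field is finitely
generated. So $R=K\cap\C[\LL]$ is the coordinate ring of an affine
surface $W$, defined over $\R$.

No fibre of $\LL\to W$ contains a divisor. Indeed, suppose the fibre
over $a$ does. Let $D$ be the union of the divisors lying over $a$ and
$\rho a$. It does not contain $\pi(\Sigma)$, so $\pi^*D$ is reduced and
Lemma \ref{divisor} applies. We get $f\in R$ with divisor $2D$. Any
$g\in R$ vanishing at $a$ and $\rho a$ has a power divisible by $f$ in
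$\C[\LL]$, and hence in $R$. So the zero set of $f$ on the surface $W$
is finite and non-empty, which is impossible.

Substituting $w^2=1-|p|^2$ turns the real elements of $R$ into real
functions on the whole of $T^*S$, polynomial in $p$. They define a
semialgebraic map $\Psi:T^*S\to W(\R)$. Its image is unbounded, and by
the above its fibres have dimension at most two. The set
$A=\Psi(\Sigma_\R)$ is compact, and it has dimension two by Proposition
\ref{key}. If its boundary $\partial A$ in $W(\R)$ were finite, then
$\Psi^{-1}(\partial A)$ would be a set of codimension at least two
separating $T^*S$. So $\partial A$ contains an arc in the smooth part
of $W$.

Choose a real $f\in R$ which is not constant on this arc. The flow of
$X_f$ preserves $\Sigma_\R$ and descends to $W$. So it preserves $A$,
$\partial A$ and $\Sigma_\R\cap\Psi^{-1}(\partial A)$. The last set is
nowhere dense in $\Sigma_\R$ and is a union of geodesics. It contains a
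relatively open piece of smooth surface on which $f$ is not constant.
The tangent planes of this surface contain the characteristic direction
$Y$, so they are Lagrangian in $\LL$. They also contain $X_f$, so $df$
vanishes on them. This is a contradiction.

Thus $R$ has transcendence degree one. Restriction to a suitable affine
line in $\LL$ embeds it in $\C[t]$. Being integrally closed, it is a
polynomial ring $\C[F]$ by L\"uroth's theorem. Conjugation and $\rho$
preserve the span of $1$ and $F$. So we can choose $F$ real, and even
or odd, and then it is represented by a reduced integral. Its generic
level is irreducible because $\C(F)=K$ is algebraically closed in
$\C(\LL)$.
\end{proof}

From now on $F$ is this generator, $N$ is its degree, and $X=X_F$.

\section{\bf The flow of the integral}\label{flow}

Let $\A\subset\C(\LL)$ and $\tilde\A\subset\C(\NN_1)$ be the fields of
rational first integrals of $X$. The field $\tilde\A$ is algebraic over
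$\A$, and $\sigma$ maps it to itself.

\begin{proposition}\label{orbits}
The field $\A$ has transcendence degree three. All orbits of $X$, on
all $\LL_E$, lie on algebraic curves of bounded degree.
\end{proposition}

\begin{proof}
\emph{Step 1. Infinitely many invariant hypersurfaces.}
Consider the smallest family of irreducible hypersurfaces in $\LL$
which contains $\overline{\pi(\Sigma)}$ and is closed under the
following operation: take a component of the preimage in $\NN_1$ which
dominates $S^\circ$, apply $\sigma$, and project back. All members are
invariant under $X$, and the family is symmetric under $\rho$.

Suppose the family is finite, with union $D$. Then $\pi^*D$ is
$2\Sigma$ plus a reduced divisor, and Lemma \ref{divisor} gives a
non-zero element of $R$ vanishing on $\Sigma$. This contradicts
Proposition \ref{key}. So the family is infinite.

\emph{Step 2. Some non-zero $b\in\A$ vanishes on $\Sigma$.}
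We use the argument of Darboux and Jouanolou \cite{Jo}. Step 1 gives
infinitely many irreducible forms $\Xi_i(v,M)$ with
$X\Xi_i=\Lambda_i\Xi_i$, where the $\Lambda_i$ are forms of degree
$N-1$. Linear relations among the $\Lambda_i$ give infinitely many
non-zero closed $1$-forms $\eta_a=\sum c_{ai}\,d\Xi_i/\Xi_i$ with
$\eta_a(X)=0$, no two of which share a polar hypersurface. Take a
shortest relation $\eta_1=\sum_{a>1}b_a\eta_a$ over $\C(\LL)$. Its Lie
derivative along $X$ shows that $b_a\in\A$. Some $b_a$ has a pole along
a pole of $\eta_1$.

So the order of vanishing along some member of the family is a
non-trivial valuation of $\A$. This property passes in both directions
through the operation of Step 1, since $\tilde\A$ is algebraic over
$\A$ and $\sigma$-invariant. Hence it holds for
$\overline{\pi(\Sigma)}$, and we obtain $b=w^jb_0+\dots\in\A$ with
$j>0$.

The function $F$ is not constant on $\Sigma$, so $F$ and $b$ are
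independent. Assume that $\A$ has transcendence degree two. By Lemma
\ref{divisor}, the element $b'=b-b\circ\sigma$ of $\tilde\A$ is not
zero. Let $I=b_0^3k^j$ as in (\ref{rem}).

\emph{Step 3. The case $\dot I\not\equiv0$.}
Here $b'$ has order $j+1$ along $\Sigma$. The residue field of a
non-trivial valuation of $\tilde\A$ has transcendence degree at most
one. So the restriction of $(b')^j/b^{j+1}$ to $\Sigma$ is algebraic
over $\C(F)$, and is constant along geodesics. Parametrize geodesics by
the Lazutkin parameter $\theta$, whose derivative in arc length is
$k^{2/3}$. By (\ref{rem}) the cube of this restriction is a constant
multiple of $(dI/d\theta)^{3j}I^{-3j-1}$. Therefore
$I=C(\theta-\theta_0)^{-3j}$ with $C\ne0$ along almost every real
geodesic. So $I$ tends to zero along it, contrary to Poincar\'e
recurrence.

\emph{Step 4. The case $\dot I\equiv0$.}
Write $Xw=\kappa w$. On $T^*S$ the Hamiltonian field of $w^2=1-|p|^2$
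equals $-2Y$ along $\Sigma$. Hence $[X,Y]=2\kappa Y$ on $\Sigma$. For
any function $f$ on $\LL$, equation (\ref{rem}) gives
$f-f\circ\sigma=\frac{2w}{k}Yf+O(w^2)$. Apply $X$ and compare with the
same formula for $Xf$. The result is $Xk=3\kappa k$. Since
$Xb_0=-j\kappa b_0$, we obtain
$$XI=0,\qquad [X,k^{-2/3}Y]=0 .$$

Let $T$ be a component of a generic level set of $F$ in $\Sigma_\R$.
The fields $X$ and $Y$ form a frame on $T$, so $I$ is a non-zero
constant on $T$. The form $\vartheta$ defined by $\vartheta(X)=0$,
$\vartheta(k^{-2/3}Y)=1$ is closed and has no zeros on the compact
surface $T$. So it has a non-zero period along some loop. Move this
loop slightly in the complexification of $T$, so that $b/w^j$ is
holomorphic and non-zero near it. Near the loop,
$s=b^{1/j}=const\cdot k^{-1/3}w+\dots$ is single-valued. Moreover $s^2$
descends locally to $\LL$, and on the complexification of $T$ its
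Hamiltonian field is a non-zero constant multiple of $k^{-2/3}Y$.

The common level sets of $F$ and $s$ are Lagrangian. Let
$J(F,s^2)=\oint\lambda$ be the action along the continuation of our
loop to nearby level sets. The derivative $\partial J/\partial(s^2)$ at
$T$ is a non-zero multiple of $\oint\vartheta$, so it is not zero. Now
$b\circ\sigma$ is algebraic over $\C(F,b)$, so $\sigma$ permutes the
level sets. It preserves $\lambda$ and fixes the original loop, so it
preserves $J$. Hence it preserves $s^2$, and $b'=0$. This is a
contradiction.

So $\A$ has transcendence degree three, and generic orbits in $\LL$ lie
on curves of bounded degree. By homogeneity and passage to the limit,
the same is true of all orbits, for all $E$.
\end{proof}

\begin{proposition}\label{single}
On the smooth compact model of a generic orbit in $\NN_E$ or $\LL_E$,
the field $X$ has no poles. This holds also for $E=0$.
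\end{proposition}

\begin{proof}
Let $E=1$. Pairs of distinct points in a fibre of $\pi$ form,
birationally, the double cover of $S^\circ\times S^\circ$ defined by
$|x-x'|$. This cover is irreducible, because the leading term of
$|x-x'|^2$ along the diagonal is a quadratic form of rank two. So the
monodromy of $\pi$ is doubly transitive, and there is no field strictly
between $\C(\LL)$ and $\C(\NN_1)$.

If $\tilde\A=\A$, then $\sigma$ acts on $\A$, and its fixed field is a
subfield of $K$ of transcendence degree three. This is impossible. So
$\C(\NN_1)=\C(\LL)\tilde\A$. In other words, the function field of one
variable $\C(\NN_1)/\tilde\A$ is obtained from $\C(\LL)/\A$ by
extending the constants.

Suppose $X$ has a non-zero polar divisor $D$ on this curve. For large
$m$ let
$$\mathcal D=X^r+a_1X^{r-1}+\dots+a_r,\qquad a_i\in\C(\LL),$$
be the Wronskian operator whose kernel is the Riemann--Roch space of
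$mD$. The automorphism $\sigma$ commutes with $X$. So it preserves this
space, taken over $\tilde\A$, and fixes each $a_i$. Thus $a_i\in\C(F)$,
and $X$ commutes with $\mathcal D$ and preserves its kernel. But $X$
raises the orders of poles along $D$, a contradiction.

Hence for $E\ne0$ generic solutions are single-valued meromorphic
functions of time. Suppose $X$ had a pole on a generic orbit in
$\NN_0$. Time is a ramified function near this pole. So continuation of
the solution along some closed loop in the time plane would stay in
$\NN_0$ and end at a different point. This would persist for all nearby
initial data, including generic ones with $E\ne0$, which is impossible.
The statement for $\LL_0$ follows by projection.
\end{proof}

We shall also need two elementary facts about periods. The first is the
period--energy relation \cite{Go}.

\begin{lemma}\label{period}
(a) If the orbits of $X_H$ through an open set have a period $\tau$
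depending analytically on the initial point, then $\tau$ is locally a
function of $H$.

(b) If all orbits of a polynomial vector field lie on algebraic curves
of degree at most $d$, then the return map along a non-constant closed
orbit, in real or complex time, has finite order.
\end{lemma}

\begin{proof}
(a) Pull back the symplectic form by the time $\tau$ map, which is the
identity. This gives $d\tau\wedge dH=0$.

(b) A transversal hyperplane meets each nearby orbit in at most $d$
points. So the iterate of order $d!$ is the identity.
\end{proof}

\section{\bf Proof of the Main Theorem \ref{main}}\label{mainproof}

By Proposition \ref{single}, generic solutions on $\LL_0$ and $\NN_0$
are rational, trigonometric or elliptic functions of time $t$. Let
$\Lambda$ be their group of periods on $\LL_0$; its rank is $0$, $1$ or
$2$ accordingly. By Lemma \ref{period}(a) and homogeneity,
\begin{equation}\label{lattice}
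F^{(N-1)/N}\Lambda\quad\text{is locally constant at generic points of }
\LL_0 .
\end{equation}
We show that $F^0=cq^N$ in every case that can occur.

\subsection{Rank zero}
The solutions are rational in $t$ and in the initial point. For real
$(x,p)\in T^*S$ put $P(x,p)=F(x,p\pm i|p|n)$. This is a real
Hamiltonian, homogeneous of degree $N$, and $X$ projects to its
Hamiltonian field. For either sign, the points $(x,p\pm i|p|n)$ coming
from any open subset of $T^*S$ are Zariski dense in $\NN_0$.

Take a small generic real surface, with coordinates $a=(a_1,a_2)$,
transversal to the flow in a level $P=c\ne0$. Let $(x,p)(t,a)$ be the
solutions through it. The flow preserves $\lambda$ on this level, so
\begin{equation}\label{lambda}
\lambda=Nc\,dt+\lambda_a,
\end{equation}
where $\lambda_a$ is a $1$-form in the variables $a$ and
$d\lambda_a\ne0$. Since $S$ is compact and analytic, the rational curve
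$x(t,a)$ stays on $S$ for real $t$. As $t\to\infty$ it tends to a point
$x_\infty(a)\in S$. We have $dx/dt=O(t^{-2})$, so (\ref{lambda}) gives
$$p=t^\nu\bigl(p_\infty(a)+O(1/t)\bigr),\quad p_\infty\ne0,\quad
\nu\ge2,\qquad\langle p_\infty,dx_\infty\rangle=0 .$$
The two limiting null lines, with directions
$p_\infty\pm i|p_\infty|n$, are distinct and transversal to $S$.

The map $x_\infty$ is not constant. Otherwise, by Zariski density, the
point $x(t)$ of every generic solution in $\NN_0$ would tend to one
point of the normalization of the complex surface. A generic null line
meets $S^\circ$ at least twice, as one sees near a null tangent line at
a non-umbilic point. For large $t$ both intersection points would lie
on the same local branch near $x_\infty$. This contradicts
transversality.

So $x_\infty$ traces an arc $C\subset S$, and $p_\infty$ is conormal to
$C$. Choose local coordinates on $S$ with $C=\{y_2=0\}$, and put
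$\eta=p_1/p_2$. Near $t=\infty$ we may use $(1/t,y_1,a_2)$ as
coordinates. The $dt$-component of (\ref{lambda}) then reads
$p_2\partial_ty_2=Nc+O(t^{-2})$. Hence $y_2=h^{\nu-1}$, where $ht$ is
holomorphic and non-zero. Now use the coordinates $(h,y_1,a_2)$. The
$dy_1$-component of (\ref{lambda}) gives $p_1=O(1/h)$, so
$\eta=O(h^{\nu-1})$. Finally,
$$p_2^2\,dy_2\wedge d\eta\wedge dy_1=\lambda\wedge d\lambda
=Nc\,dt\wedge d\lambda_a$$
shows that $\partial\eta/\partial a_2$ has order exactly $\nu$ in $h$.
Therefore
$$\eta-g(y_1)y_2=h^\nu\zeta$$
for some function $g$, and $(h,y_1,\zeta)$ are again coordinates.

Write $P=p_2^Nf(y_1,y_2,\eta-gy_2)$. Since $P=c$, we have
$$f(y_1,h^{\nu-1},h^\nu\zeta)=O(h^{N\nu}).$$
So $f$ vanishes to order at least $N$ in its last two arguments. The
functions $y_1,y_2,\eta$ are local coordinates on $\C P^3$ near a
limiting line. Thus $F^0$ has multiplicity at least $N$ along the
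Zariski closure $B$ of the set of limiting lines.

The curve $B$ is irreducible, being the closure of the image of $\NN_0$
under a rational map, and it is Legendrian. For $x\in C$ it contains
both null normals $z,z'\in l_x$ of $C$. The plane $z^\perp$ meets a
Legendrian curve at $z$ with multiplicity at least three, and it
contains $z'$. A plane Legendrian curve is a line, and $B$ cannot equal
$l_x$ for all $x\in C$. So $B$ is not planar, and $\deg B\ge4$.

A generic plane therefore contains five points of $B\cup l_\infty$, no
three collinear. At each of them $F^0$ has multiplicity at least $N$.
As $5N>4N$, B\'ezout's theorem shows that the conic through them is a
component of the plane section of $\{F^0=0\}$. Removing it and
repeating, we find that the section is this conic taken $N$ times.
Hence $F^0=cq^N$.

\subsection{Rank two}
Let $V$ be an irreducible component of
$\{(Z,u):u^N=F^0(Z)\}$. By (\ref{lattice}), $u^{N-1}\Lambda$ is a fixed
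lattice $\Lambda_0$ at generic points of $V$. Choose a linear function
of $(v,M)$ which is not constant on generic orbits. Let
$z_1,\dots,z_m$ be its zeros, with multiplicity, on the elliptic curve
through the null line $\ell$ given by $Z$. Put
$$\Theta(Z,u)=u^{N-1}\sum_{i=1}^m\int_{z_i}^{\ell}dt\ \in\C/\Lambda_0 .$$
The map $\Theta$ is rational, since the isomorphism between the
Jacobian of the orbit and $\C/\Lambda_0$ which matches the
differentials is unique. It is non-constant and invariant under
scaling.

The form $\beta=u\,d\Theta$ does not change when $u$ is multiplied by
an $N$-th root of unity. So it descends to a rational $1$-form on
$\C^4$, homogeneous of weight two. On the normalization of $V$ the map
$\Theta$ is regular in codimension one, because its target is compact.
So $\beta$ has no poles, and $\beta=\sum b_{ij}Z_i\,dZ_j$. It
annihilates the Euler field and satisfies $\beta\wedge d\beta=0$. Hence
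$\beta=A_1dA_2-A_2dA_1$ for two independent linear forms. From
$d\beta=du\wedge d\Theta$ we get $dF^0\wedge dA_1\wedge dA_2=0$. By
Lemma \ref{power}(a), $F^0$ depends on $v$ only. Its solutions are then
linear in $t$. So rank two does not occur.

\subsection{Rank one}
Let $\ell$ be a generic point of $\{F=1\}\subset\LL_0$, with
$\Lambda=\tau\mathbb Z$. Put $\zeta=e^{2\pi i/N}$. The point
$\zeta\ell$ lies on the same level, and by homogeneity its orbit has
period $\zeta\tau$. Apply Lemma \ref{period}(b) to $X$ on the union of
all $\LL_E$. For some $m\ge1$, all orbits starting near $\zeta\ell$
have a period close to $m\zeta\tau$.

For generic small $E$ the level $\{F=1\}\subset\LL_E$ is irreducible,
by Proposition \ref{generator}. By Lemma \ref{period}(a) all its
generic orbits have the same periods. This level passes near both
$\ell$ and $\zeta\ell$. Letting $E\to0$, we see that $m\zeta\tau$ is a
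period of the orbit of $\ell$. So $\zeta$ is real, and $N\le2$. If
$N=1$, then $F^0$ is a quadratic form in $Z$, as required.

\subsection{Rank one and $N=2$}
Write $F=H_0+H_1+H_2$, where
$$H_0=\langle aM,M\rangle,\qquad H_1=\langle bM,v\rangle,$$
and $H_2$ is a quadratic form in $v$.

First, $H_0\ne0$. Otherwise the equation for $v(t)$ does not involve
$M$. If $v(t)$ is non-constant on generic null orbits, the period
depends on $v$ only, and by (\ref{lattice}) so does $F^0$. If $v(t)$ is
constant, the same conclusion is immediate. But then the rank is zero.

We now work on the real part of $\LL$. Rescaling $M$ shows that the
orbits of
$$F_\varepsilon=H_0+\varepsilon H_1+\varepsilon^2H_2$$
lie on algebraic curves of bounded degree, for all $\varepsilon$
including $0$. For the Euler top $H_0$ the length $|M|$ is conserved,
so generic real orbits are closed. By Lemma \ref{period}(a) and
homogeneity, the period of $M(t)$ is $const\cdot|H_0|^{-1/2}$ in each
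family of non-constant periodic solutions. If $a$ has three distinct
eigenvalues, this contradicts the logarithmic growth of the period near
the separatrix. If $a_1=a_2\ne a_3$, the period is
$\pi/|(a_3-a_1)M_3|$, which forces $a_1=0$. So up to a factor
$H_0=J^2$, where $J=M_3$ or $J=|M|$.

The flow of $J$ is periodic; denote averages along it by a bar. By
Lemma \ref{period}(b), with $\varepsilon$ as an extra variable, the
return map of $F_\varepsilon$ near a generic orbit of $J$ has finite
order. It is the identity for $\varepsilon=0$, and hence for all small
$\varepsilon$. So every term of the averaged normal form of
$F_\varepsilon$ is a function of $J$: the first term which is not would
displace the return map. The first term $\overline{H_1}$ is odd in $v$,
so it vanishes. The second term is homogeneous of degree zero in $M$,
so
\begin{equation}\label{avg}
\overline{H_2}-\tfrac12\overline{\{H_1,\chi\}}=const,
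\qquad\text{where }\{J^2,\chi\}=H_1 .
\end{equation}

\emph{Let $J=M_3$.} Take $\chi=\chi_1/(2J)$, where $\chi_1$ is a
polynomial with $\{J,\chi_1\}=H_1$. Then
$$\overline{\{H_1,\chi\}}=\frac{\overline{\{H_1,\chi_1\}}}{2J}
-\frac{\overline{H_1^2}}{2J^2}.$$
Multiply (\ref{avg}) by $J^2$ and let $J\to0$. We find that $H_1$
vanishes on $\{M_3=0\}$. Together with $\overline{H_1}=0$ this gives
$H_1=M_3(c_1v_1+c_2v_2)$. A shift of the origin removes this term. Now
repeat the argument with $H_2$ as the first order perturbation. Its
average is constant, and $H_2-\overline{H_2}$ vanishes on $\{M_3=0\}$.
So $H_2$ is constant, and $F^0=M_3^2$.

\emph{Let $J=|M|$.} After a shift of the origin, $b$ is symmetric. Put
$m=M\times bM$ and $\psi=\langle m,v\rangle$. By (\ref{bracket}),
$$\{J^2,H_1\}=2\psi,\qquad\{J^2,\psi\}=-2J^2H_1,$$
so we can take $\chi=-\psi/(2J^2)$. A quadratic form $g(v)$ has average
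$\frac12(\operatorname{tr}g-g(M)/J^2)$. Formula (\ref{bracket})
expresses $\{H_1,\psi\}$ as a quadratic form in $v$ plus a term
independent of $v$; here the latter is zero, the coefficients of the
form are quadratic in $M$, and its value at $v=M$ is $-|m|^2$. Also
$\overline{\psi^2}=|m|^2/2$. Hence
$$-2\overline{\{H_1,\chi\}}
=\frac{\overline{\{H_1,\psi\}}}{J^2}+\frac{2\overline{\psi^2}}{J^4}
=\frac{g_1(M)}{J^2}+\frac{3|m|^2}{2J^4}$$
for some quadratic form $g_1$. By (\ref{avg}), $|M|^2$ divides
$$|m|^2=|M|^2|bM|^2-\langle bM,M\rangle^2 .$$
So $b$ is scalar and $H_1=0$. Then (\ref{avg}) shows that $H_2$ is
constant. Thus $F^0=|M|^2=-\langle x,v\rangle^2$. In both cases
$F^0=cq^2$.

\subsection{End of the proof}
The two examples prove the ``if'' part. Conversely, suppose that $S$ is
not an ellipsoid and has a non-constant polynomial integral.

If $S$ is algebraic, we have shown that the generator $F$ of $R$
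satisfies $F^0=cq^N$. By Lemma \ref{power}(b), $S$ is a surface of
revolution and $q$ is a multiple of the angular momentum about its
axis. The function $q$ lies in $\C[F]$ and has degree one, so it also
generates $R$.

If $S$ is not algebraic, Proposition \ref{algebraic} gives $F^0=cq^N$
for every reduced integral $F$. Again $S$ is a surface of revolution.
Its axis is unique, since $S$ is not a sphere, so $q$ is unique up to a
factor. The integral $F-cq^N$ is divisible by $|v|^2$. Induction on $N$
shows that $F$ is a polynomial in $q$ on the level $|v|=1$. Theorem
\ref{main} is proved. \qed

\end{document}
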